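\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Defn}[Thm]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\To}{\longrightarrow}
\newcommand{\RcHom}{\mathrm R\mathcal Hom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\begin{center}
{\LARGE\bfseries t-structures on a projective variety\\[1mm] and the Albanese map}
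\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\parbox{115mm}{\small\hspace*{1em}
We prove that every t-structure on the derived category of a smooth projective variety restricts
to the fibres of the Albanese map, and that the restrictions determine it up to a shift by the
Albanese dimension. As applications we describe, up to a uniformly bounded shift, all t-structures
on varieties finite over an abelian variety, and we reduce the same problem for a product with such
a variety to the other factor.}\end{center}

\section{Introduction}

\noindent Gorodentsev, Kuleshov and Rudakov \cite{GKR} found two kinds of behaviour for bounded
t-structures on a curve. In positive genus, every one of them is obtained from coherent sheaves by
a shift and a single tilt. On $\PP^1$ there are also exceptional t-structures, which can be
arbitrarily far from the standard one. The purpose of this paper is to find what governs this
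difference in higher dimension.

Two special classes of t-structures are known to be constrained by the Albanese map.
The shift-invariant ones are the semiorthogonal decompositions. Kawatani and Okawa \cite{KO} proved
that these are preserved by $\Pic^0$, and Pirozhkov \cite{Pi} that they are linear over the Albanese
variety. The second class comes from numerical Bridgeland stability conditions. Using an invariance
theorem of Polishchuk \cite{Po1}, Fu, Li and Zhao \cite{FLZ} proved that all points are stable for
such a condition when the Albanese map is finite. Both arguments rest on invariance under $\Pic^0$.
A general t-structure has no such invariance: already on an elliptic curve it can depend on an
arbitrary set of line bundles of degree zero. For arbitrary bounded t-structures, Neeman \cite{Ne}
proved that any two are at a finite distance, but this distance admits no uniform bound.

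We show that the Albanese map controls \emph{all} t-structures, bounded or not, on every smooth
projective variety. No central charge, chain condition or compatibility with tensor products is
assumed. From the papers above we borrow the idea of twisting by $\Pic^0$, but we apply it to a
single truncation triangle. We then recover the t-structure from local data by duality.

Section~\ref{DEF} contains the definitions. In Section~\ref{ALB} we prove the main result,
Theorem~\ref{main}: a t-structure restricts to the Albanese fibres, and the restrictions determine
it up to a shift by the dimension of the Albanese image.

Section~\ref{FIN} treats $n$-dimensional varieties with finite Albanese map, for example abelian
varieties and their smooth subvarieties. Every nontrivial t-structure on such a variety turns out
to be bounded, and its core lies in $n+1$ consecutive degrees (Theorem~\ref{finite}). This bound is
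sharp. Moreover, points are semistable for every t-stability. For $n=1$ we recover the description
of t-structures in positive genus given in \cite{GKR}.

In Section~\ref{GEN} we show that on any smooth projective variety $X$ a t-structure is determined,
up to a shift by $2\dim X$, by the truncations of one fixed object (Theorem~\ref{det}). In
Section~\ref{PROD} we combine the two methods: if $B$ has finite Albanese map, then a t-structure on
$B\times F$ is close to a constant family of t-structures on $F$ (Theorem~\ref{product}).

Finally, in Section~\ref{REG} we construct analogues of the exceptional t-structures on every variety
with $H^1(\cO_X)=0$. We do not classify the t-structures on these varieties, in particular on K3
surfaces. Also, in dimension at least three our descriptions hold up to a bounded shift and are not
exact lists.

\section{Definitions and basic examples}\label{DEF}

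\noindent Varieties are irreducible and defined over $\CC$. Throughout, $X$ is smooth and
projective of dimension $n\ge1$, and $D(X)=D^b(\Coh X)$. Functors are derived unless the contrary is
said. We write $\cH^i(E)$ for the cohomology sheaves of $E$, and $D^{\le m}$, $D^{\ge m}$ for the
standard subcategories of $D(X)$. As usual, $\Hom^i(E,F)=\Hom(E,F[i])$.

We write a t-structure on a triangulated category $\T$ as the pair
$(\U,\V)=(\T^{\le0},\T^{\ge1})$. Thus $\U[1]\subset\U$, each of $\U$, $\V$ is the
$\Hom$-orthogonal of the other with $\Hom(\U,\V)=0$, and every object $E$ has a \emph{truncation
triangle}
\begin{equation}\label{tri}
R\To E\To K\To R[1]
\end{equation}
with $R\in\U$ and $K\in\V$. If the map $E\to K$ is zero, then $E\in\U$. The core is
$\U\cap\V[1]$. The t-structure is \emph{trivial} if $\U=0$ or $\V=0$.

\begin{Defn}
Two full subcategories $\U$, $\U'$ closed under $[1]$ are at distance at most $c$ if
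$\U[c]\subset\U'$ and $\U'[c]\subset\U$. The distance between t-structures is the distance between
their first halves. The amplitude of a t-structure on $D(X)$ is the least $w$ such that
$D^{\le m-w}\subset\U\subset D^{\le m}$ for some $m$.
\end{Defn}

A t-structure of finite amplitude is bounded. Recall that the t-structures $(\U',\V')$ with
$\U[1]\subset\U'\subset\U$ correspond to the torsion pairs in the core of $(\U,\V)$; they are called
its \emph{tilts} (\cite{HRS}, \cite[\S1.1]{Po1}). So amplitude at most $1$ means a tilt of a shift
of the standard t-structure.

Another example is the image of the standard t-structure under the duality
$\RcHom(\,\cdot\,,\omega_X[n])$. Its core contains all the sheaves $\cO_x$ and also $\cO_X[n]$, and its
amplitude is $n$. We call it the \emph{dual} t-structure.

As in \cite[\S\S6, 7]{GKR}, we study truncation triangles through the following property.

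\begin{Defn}
A distinguished triangle \eqref{tri} is orthogonal if\/ $\Hom^{\le0}(R,K)=0$.
\end{Defn}

\begin{Lem}\label{unique}
Let $R\to E\to K$ and $R'\to E\to K'$ be orthogonal triangles such that
$\Hom^{\le0}(R,K')=\Hom^{\le0}(R',K)=0$. Then $R\cong R'$.
\end{Lem}
\begin{proof}
The map $R\to E$ lifts uniquely to $R'$, and $R'\to E$ lifts uniquely to $R$. By orthogonality the
identity is the only endomorphism of $R$ over $E$, and the same holds for $R'$. Hence the two lifts
are mutually inverse.
\end{proof}

\begin{Lem}\label{open}
Let $T$ be a smooth variety and $\mathcal R,\mathcal K\in D^b(\Coh(X\times T))$. Then the condition
$\Hom^{\le0}(\mathcal R_t,\mathcal K_t)=0$ is Zariski open in $t\in T$.
\end{Lem}
\begin{proof}
The direct image of $\RcHom(\mathcal R,\mathcal K)$ on $T$ is a perfect complex with fibres
$\RHom(\mathcal R_t,\mathcal K_t)$. Apply semicontinuity.
\end{proof}

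For a closed subset $Z\subset X$, let $D_Z$ be the subcategory of objects whose cohomology sheaves
are supported on $Z$. We use two standard facts. An object whose support is a disjoint union of
closed subsets splits accordingly. If $K\in D_Z$ and $W\supset Z$ is open, then
\begin{equation}\label{nbhd}
\Hom_X(E,K)=\Hom_W(E|_W,K|_W)\qquad\text{for all }E\in D(X).
\end{equation}

\begin{Defn}
A t-structure on $D(X)$ restricts to $Z$ if the truncation triangle of every object of $D_Z$ lies in
$D_Z$. Its restriction is the t-structure $(\U\cap D_Z,\V\cap D_Z)$ on $D_Z$.
\end{Defn}

\section{Restriction to the Albanese fibres}\label{ALB}

\noindent Let $a:X\to A$ be a morphism to an abelian variety, for instance the Albanese map.

\begin{Thm}\label{main}
Put $s=\dim a(X)$.
\begin{enumerate}
\item Every t-structure on $D(X)$ restricts to every fibre of $a$, and to every connected component
of a fibre.
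\item Two t-structures with the same restrictions to all fibres are at distance at most $s$.
\end{enumerate}
\end{Thm}

The two statements follow from Propositions \ref{support} and \ref{recover}, respectively.

\begin{Prop}\label{support}
Let $Z$ be a union of connected components of a fibre of $a$. If $R\to E\to K$ is an orthogonal
triangle and $E\in D_Z$, then $R,K\in D_Z$.
\end{Prop}
\begin{proof}
Any $P\in\Pic^0A$ is trivial near the point $a(Z)$, so $E\otimes a^*P\cong E$ by \eqref{nbhd}.
Twisting the triangle, we obtain another orthogonal triangle
\[R\otimes a^*P\To E\To K\otimes a^*P.\]
Let $\Omega\subset\Pic^0A$ be the set of those $P$ for which
\[\Hom^{\le0}(R\otimes a^*P,K)=\Hom^{\le0}(R,K\otimes a^*P)=0.\]
It contains the trivial bundle, and it is open by Lemma~\ref{open}. Lemma~\ref{unique} gives
$R\otimes a^*P\cong R$ for $P\in\Omega$. We need a form of a well-known observation going back to
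Mukai \cite{Mu}.

\begin{Lem}\label{mukai}
Let $\mathcal F$ be a coherent sheaf on $X$ such that $\mathcal F\otimes a^*P\cong\mathcal F$ for all $P$ in a
nonempty open subset $\Omega\subset\Pic^0A$. Then $\mathcal F$ is supported on finitely many fibres of $a$.
\end{Lem}

By the lemma, applied to the sheaves $\cH^i(R)$, the object $R$ is supported on finitely many
fibres. The same is then true for $K$. Write $R=R_Z\oplus R'$ and $K=K_Z\oplus K'$, where
$R_Z,K_Z\in D_Z$ and the supports of $R'$, $K'$ do not meet $Z$. Restricting the triangle to
$X\setminus Z$ and using \eqref{nbhd}, we get $R'\cong K'[-1]$. So $\Hom(R',R')$ is a direct summand of
$\Hom^{-1}(R,K)=0$. Hence $R'=K'=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mukai}]
Otherwise the support of $\mathcal F$ contains an irreducible curve not contracted by $a$. Let
$\nu:C\to X$ be its normalization. The underived pullback $\nu^*\mathcal F$ modulo torsion is a vector
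bundle of some rank $r>0$. Taking determinants, we see that $(a\nu)^*P^{\otimes r}$ is trivial for
$P\in\Omega$, and therefore for all $P\in\Pic^0A$. Since $\Pic^0A$ is divisible, the homomorphism
$(a\nu)^*:\Pic^0A\to\Pic^0C$ is zero. But its dual is the homomorphism from the Jacobian of $C$ to
$A$ induced by the nonconstant map $a\nu$, and this one is not zero.
\end{proof}

Next we explain how to return from the fibres to $X$. Let $f:X\to Y$ be any morphism to a smooth
projective variety. For a t-structure $(\U,\V)$ on $D(X)$ put
\[\U^f=\{E\in D(X)\mid E\otimes f^*\cO_y\in\U\ \text{ for all closed points }y\in Y\}.\]
The object $E\otimes f^*\cO_y$ is supported on $f^{-1}(y)$. So $\U^f$ depends only on the
intersections $\U\cap D_{f^{-1}(y)}$.

\begin{Prop}\label{recover}
Suppose that $(\U,\V)$ restricts to all fibres of $f$, and put $s=\dim f(X)$. Then
\[\U^f[s]\subset\U\subset\U^f.\]
\end{Prop}
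\begin{proof}
Write $E_y=E\otimes f^*\cO_y$. Let $E\in\U$, and let $R\to E_y\to K$ be the truncation triangle. By
assumption $K$ is supported on $f^{-1}(y)$. On some neighbourhood $W$ of $y$ the sheaf $\cO_y$ has a
finite resolution by free sheaves. Thus on $f^{-1}(W)$ the object $E_y$ is an iterated extension of
objects $E[j]$ with $j\ge0$. By \eqref{nbhd},
\[\Hom_{f^{-1}(W)}(E[j],K)=\Hom_X(E[j],K)=0\qquad(j\ge0).\]
Using \eqref{nbhd} once more, we get $\Hom(E_y,K)=0$. So $E_y\in\U$, which proves the second
inclusion.

Now let $E\in\U^f$ and $F\in\V$. Consider the complex
\[\mathcal M=f_*\RcHom(F,E\otimes\omega_X[n])\in D(Y).\]
The projection formula and Serre duality give
\[\mathrm R\Gamma(Y,\mathcal M\otimes\cO_y)=\RHom(E_y,F)^*,\qquad
  \mathrm R\Gamma(Y,\mathcal M)=\RHom(E,F)^*.\]
Since $E_y\in\U$, the first complex is concentrated in degrees $\le-1$ for every $y$. By Nakayama's
lemma $\cH^i(\mathcal M)=0$ for $i\ge0$. The cohomology sheaves of $\mathcal M$ are supported on $f(X)$,
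which has dimension $s$. Hence the second complex is concentrated in degrees $\le s-1$. In
particular $\Hom(E[s],F)=0$. As $F\in\V$ is arbitrary, $E[s]\in\U$.
\end{proof}

If two t-structures have the same restrictions to the fibres of $a$, then
$\U[s]\subset\U^a[s]=\U'^a[s]\subset\U'$, and symmetrically. Theorem~\ref{main} is proved.

The bound $s$ cannot be lowered. If $a$ is finite, the standard and the dual t-structures have the
same restrictions to all fibres, and they are at distance $n$.

The subcategory $\U^a$ is closed under tensoring with vector bundles from $A$, so we also get the
following.

\begin{Cor}
For every t-structure on $D(X)$ and every vector bundle $N$ on $A$ we have
$\U\otimes a^*N[s]\subset\U$.
\end{Cor}

When $\U[1]=\U$, this is the linearity of semiorthogonal decompositions proved in \cite{Pi}.

\section{Varieties with finite Albanese map}\label{FIN}

\noindent We begin with the truncations of a point.

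\begin{Prop}\label{point}
Let $x\in X$ be an isolated point of its Albanese fibre. Then in every orthogonal triangle
$R\to\cO_x\to K$ either $R=0$ or $K=0$.
\end{Prop}
\begin{proof}
By Proposition~\ref{support} both $R$ and $K$ are supported at $x$. Suppose that both are nonzero.
Let $\cH^u(R)$ be the highest nonzero cohomology sheaf of $R$, and $\cH^b(K)$ the lowest one of $K$.
The first has $\cO_x$ as a quotient and the second has it as a subsheaf. Therefore
\[\Hom^{b-u}(R,K)=\Hom(\cH^u(R),\cH^b(K))\ne0,\]
and so $b>u$. The long exact sequence now shows that $\cH^u(R)\to\cH^u(\cO_x)$ is injective and
$\cH^b(\cO_x)\to\cH^b(K)$ is surjective. Thus $u=b=0$, a contradiction.
\end{proof}

\begin{Thm}\label{finite}
Suppose that the Albanese map of $X$ is finite. Then for every nontrivial t-structure $(\U,\V)$ on
$D(X)$ there is an integer $m$ such that
\[D^{\le m-n}\subset\U\subset D^{\le m}.\]
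In particular, the t-structure is bounded, and the objects of its core have cohomology only in degrees
$m-n,\dots,m$. For every $x\in X$ the core contains $\cO_x[-m]$ or $\cO_x[-m+1]$.
\end{Thm}
\begin{proof}
By Proposition~\ref{point}, each object $\cO_x[-i]$ lies in $\U$ or in $\V$. So there is
$p(x)\in\ZZ\cup\{\pm\infty\}$ such that
\[\cO_x[-i]\in\U\ \text{ for } i\le p(x),\qquad \cO_x[-i]\in\V\ \text{ for } i>p(x).\]
Near $x$, an object $E$ is isomorphic to a bounded complex of free sheaves which is minimal at $x$.
The rank of its term of degree $i$ equals
\[\dim\Hom(E,\cO_x[-i])=\dim\Hom(\cO_x[-i-n],E).\]
Consequently:
\begin{enumerate}
\item[(i)] an object of $\U$ is, near $x$, a complex of free sheaves in degrees $\le p(x)$;
\item[(ii)] an object of $\V$ is, near $x$, a complex of free sheaves in degrees $>p(x)-n$.
\end{enumerate}

We claim that there are no points $x,z$ and integer $i$ with $p(z)<i<p(x)$. Suppose that there are.
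Choose an irreducible curve $C\subset X$ through $x$ and $z$. Let $\eta$ be its generic point, and
$k$ the residue field of the regular local ring $\cO_{X,\eta}$, which has dimension $n-1$. Localizing
the truncation triangle of $\cO_C[-i]$, we get a triangle
\[R_\eta\To k[-i]\To K_\eta.\]
The first arrow is zero by (i) at the point $z$. By (ii) at the point $x$, the complex $K_\eta$
consists of free modules in degrees $j>p(x)-n$. For these $j$ we have $i-j<n-1$, so
$\Ext^{i-j}(k,\cO_{X,\eta})=0$. Hence the second arrow is zero too. This is impossible since $k\ne0$,
and the claim is proved.

If $p$ is identically $+\infty$, then $\V=0$ by (ii). If it is identically $-\infty$, then $\U=0$ by
(i). So the claim shows that $p$ has a finite maximum $m=p(x_0)$ and takes values in $\{m-1,m\}$.
This gives the last statement of the theorem, and (i) gives $\U\subset D^{\le m}$.

Let $F\in\V$. By (ii), $F$ is everywhere locally a complex of free sheaves in degrees $\ge m-n$.
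Therefore $F\in D^{\ge m-n}$ and the sheaf $\cH^{m-n}(F)$ is torsion free. This sheaf vanishes near
$x_0$, again by (ii), so it is zero. Thus $\V\subset D^{\ge m-n+1}$, that is, $D^{\le m-n}\subset\U$.
\end{proof}

The dual t-structure shows that the amplitude $n$ is attained. The function $p$ plays the role of a
perversity in the sense of \cite{AB}, although our t-structure need not be local on $X$. In dimensions
one and two the theorem gives an exact description.

\begin{Cor}
Let $X$ be a curve or a surface with finite Albanese map. The nontrivial t-structures on $D(X)$ are
exactly those obtained from a shift of the standard one by $n$ successive tilts.
\end{Cor}
\begin{proof}
Tilts of bounded t-structures are bounded, hence nontrivial. For curves the converse is
Theorem~\ref{finite}. Let $n=2$ and $D^{\le m-2}\subset\U\subset D^{\le m}$. Denote by $\U_1$ the
extension closure of $\U$ and $D^{\le m-1}$. It consists of those $E\in D^{\le m}$ for which $\cH^m(E)$
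is an iterated extension of quotients of sheaves $\cH^m(E')$ with $E'\in\U$. Since $\Coh X$ is
noetherian, such sheaves form a torsion class. So $\U_1$ defines a tilt of the shifted standard
t-structure. By construction $\U_1[1]\subset\U\subset\U_1$, so $\U$ defines a tilt of $\U_1$.
\end{proof}

Specific t-structures on abelian surfaces, related to the boundary of the space of stability
conditions, are studied in \cite{Po2}.

Let us turn to t-stabilities \cite[Definition 3.1]{GKR}. A t-stability is a linearly ordered family
of semistable subcategories $\Pi_\varphi$, permuted by the shift, with
$\Hom^{\le0}(\Pi_\psi,\Pi_\varphi)=0$ for $\psi>\varphi$, such that every object has a finite
Harder--Narasimhan system. The first triangle of such a system is orthogonal
\cite[Proposition 4.2]{GKR}. Every cut of the ordered set defines a t-structure, for which each
$\Pi_\varphi$ lies in $\U$ or in $\V$ according to its side of the cut \cite[Lemma 5.1]{GKR}.

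\begin{Thm}
Suppose that the Albanese map of $X$ is finite, and fix any t-stability on $D(X)$.
\begin{enumerate}
\item All the sheaves $\cO_x$ are semistable. More generally, so are the objects $\Psi(\cO_y)$ for
every equivalence $\Psi:D(Y)\to D(X)$, where $Y$ has finite Albanese map.
\item If at least two of the $\Pi_\varphi$ are nonzero, then the cohomology sheaves of all objects of a
given $\Pi_\varphi$ lie in $n+1$ consecutive degrees.
\end{enumerate}
\end{Thm}
\begin{proof}
The first statement follows from Proposition~\ref{point}, applied to $X$ and to $Y$. For the second,
take a cut separating two nonzero semistable subcategories. The resulting t-structure is nontrivial,
hence bounded. If $\Pi_\varphi\ne0$, each of its shifts lies in $\U$ or in $\V$, and by boundedness both
cases occur. So $\Pi_\varphi[k]\subset\U$ and $\Pi_\varphi[k-1]\subset\V$ for some $k$. Then
$\Pi_\varphi[k]$ lies in the core, and Theorem~\ref{finite} applies.
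\end{proof}

For example, by Mukai's equivalence \cite{Mu} every line bundle on an abelian variety is semistable
for every t-stability.

\section{Truncations of a generator}\label{GEN}

\noindent Let $\T$ be a triangulated category. We say that $G\in\T$ \emph{generates $\T$ in $d$
steps} if every object is a direct summand of an iterated extension of $d+1$ objects, each a finite sum
of shifts of $G$ (see \cite[\S2.2]{BV}). By a theorem of Rouquier \cite[Proposition 7.9]{Ro}, some
object generates $D(X)$ in $2n$ steps.

Fix such $G$ and $d$. For a t-structure $(\U,\V)$ let
\begin{equation}\label{gen}
R_k\To G[k]\To K_k\qquad(k\in\ZZ)
\end{equation}
be the truncation triangles. Let $\U_G\subset\U$ be the closure of the objects $R_k$ under $[1]$,
extensions and direct summands. Let $\V_G\subset\V$ be the closure of the $K_k$ under $[-1]$,
extensions and direct summands.

Generators are used to compare bounded t-structures in \cite{Ne}. The point of the next theorem is
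that, once $G$ is replaced by its truncations, the bound no longer depends on the t-structure.

\begin{Thm}\label{det}
For every t-structure on $\T$ we have $\U[d]\subset\U_G$ and $\V[-d]\subset\V_G$. In particular, two
t-structures with isomorphic objects $R_k$ for all $k$ are at distance at most $d$.
\end{Thm}
\begin{proof}
By duality it suffices to treat $\U$. We prove the following by induction on $j$.
\begin{quote}\itshape
If $M$ is an iterated extension of $j+1$ finite sums of shifts of $G$, then there is a distinguished
triangle $M'\to M\to M''$ with $M'\in\U_G[-j]$ and $M''\in\V$.
\end{quote}
For $j=0$ take a sum of triangles \eqref{gen}. For $j>0$ there is a distinguished triangle
$M\to P\to N$ in which $P$ is a sum of shifts of $G$ and $N$ is an iterated extension of $j$ such sums.
Choose triangles
\[P'\To P\To P'',\qquad N'\To N\To N''\]
with $P'\in\U_G$, $N'\in\U_G[-j+1]$ and $P'',N''\in\V$. The composition $P'\to N\to N''$ is zero, so
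$P'\to N$ lifts to $N'$. The $3\times3$ lemma \cite[Proposition 1.1.11]{BBD} completes the resulting
commutative square and gives distinguished triangles
\[M'\To M\To M'',\qquad M'\To P'\To N',\qquad M''\To P''\To N''.\]
Here $M'$ is an extension of $P'$ and $N'[-1]$, so it lies in $\U_G[-j]$. Similarly, $M''$ is an
extension of $P''$ and $N''[-1]$, so it lies in $\V$. This completes the induction.

An object $E\in\U$ is a direct summand of some such $M$ with $j=d$. Since $\Hom(E,M'')=0$, the
inclusion $E\to M$ factors through $M'$. Hence $E$ is a direct summand of $M'$, and $E[d]\in\U_G$.
\end{proof}

We give two consequences for $\T=D(X)$, with $d=2n$. The first replaces the invariance under $\Pic^0$
which general t-structures lack.

\begin{Cor}
Let $g$ be an element of the connected algebraic group $\Gamma=\Aut^0X\ltimes\Pic^0X$. Every
t-structure on $D(X)$ is at distance at most $8n$ from its image under $g$.
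\end{Cor}
\begin{proof}
Let $\Omega$ be the set of $h\in\Gamma$ such that
$\Hom^{\le0}(R_k,hK_l)=\Hom^{\le0}(hR_k,K_l)=0$ for all $k,l$. For $h\in\Omega$ we have
$\Hom(\U_G,h\V_G)=0$. By Theorem~\ref{det} this gives $\Hom(\U[2d],h\V)=0$, that is,
$\U[2d]\subset h\U$. In the same way $h\U[2d]\subset\U$.

By Lemma~\ref{open}, $\Omega$ is a countable intersection of open neighbourhoods of the identity. As
$\CC$ is uncountable, $\Omega$ meets $g\Omega^{-1}$. So $g$ is a product of two elements of $\Omega$,
and the distance is at most $4d$.
\end{proof}

\begin{Cor}
The bounded t-structures on $D(X)$ can be divided into countably many classes so that any two in the
same class are at distance at most $2n$.
\end{Cor}
\begin{proof}
For a bounded t-structure, $R_k=0$ for $k\ll0$ and $R_k=G[k]$ for $k\gg0$. By Theorem~\ref{det} it is
enough to show that, for a fixed $E$, only countably many objects $R$ occur in orthogonal triangles
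$R\to E\to K$.

Choose a countable algebraically closed field $k_0\subset\CC$ over which $X$ and $E$ are defined.
Spread the triangle out to a family $R_t\to E\to K_t$ over a smooth variety $T$ defined over $k_0$. By
Lemma~\ref{open}, the orthogonal members form a nonempty open subset $T^\circ\subset T_\CC$. By Lemmas
\ref{open} and \ref{unique}, the isomorphism class of $R_t$ is Zariski locally constant on $T^\circ$,
hence constant. Since $T(k_0)$ is dense in $T_\CC$, the object $R$ is defined over $k_0$. There are only
countably many such objects.
\end{proof}

\section{t-structures on a product}\label{PROD}

\noindent Let $X=B\times F$, where $B$ and $F$ are smooth and projective and the Albanese map of $B$ is
finite. Denote the projections by $\pi:X\to B$ and $q:X\to F$, and the inclusion of the fibre over
$y\in B$ by $i_y:F\to X$. For a subcategory $\mathcal W\subset D(F)$ put
\[\mathcal W^B=\{E\in D(X)\mid i_z^*E\in\mathcal W\ \text{ for all }z\in B\}.\]
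This is a fibrewise analogue of the constant families of Abramovich and Polishchuk \cite{AP}.

\begin{Thm}\label{product}
Let $(\U,\V)$ be a t-structure on $D(X)$, and let $y\in B$. Then
\[\U_y=\{M\in D(F)\mid i_{y*}M\in\U\},\qquad \V_y=\{M\in D(F)\mid i_{y*}M\in\V\}\]
is a t-structure on $D(F)$, and $\U$ is at distance at most $9n$ from $(\U_y)^B$.
\end{Thm}
\begin{proof}
The fibres of $\pi$ are connected components of fibres of a morphism to an abelian variety. By
Theorem~\ref{main} the t-structure restricts to them, so Proposition~\ref{recover} applies to $\pi$.
Write $D_y=D_{\pi^{-1}(y)}$. We use the following lemma, proved below.

\begin{Lem}\label{push}
If $R\in\U\cap D_y$ and $K\in\V\cap D_y$, then $\Hom^{\le0}(q_*R,q_*K)=0$.
\end{Lem}

Since $q_*i_{y*}$ is the identity, the lemma gives $\Hom(\U_y,\V_y)=0$. For $M\in D(F)$, apply $q_*$
to the truncation triangle $R\to i_{y*}M\to K$. We get a triangle $q_*R\to M\to q_*K$, and we check
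that its outer terms lie in $\U_y$ and $\V_y$.

Let $K'\in\V\cap D_y$. Near the fibre, the object $i_{y*}q_*R=q^*q_*R\otimes\pi^*\cO_y$ is an iterated
extension of objects $q^*q_*R[j]$ with $j\ge0$. By the lemma
$\Hom(q^*q_*R[j],K')=\Hom^{-j}(q_*R,q_*K')=0$. Using \eqref{nbhd}, we see that $i_{y*}q_*R$ is left
orthogonal to $\V\cap D_y$. Since the t-structure restricts to the fibre, $q_*R\in\U_y$.

Let $R'\in\U\cap D_y$. Then $i_y^*R'=q_*(R'\otimes\pi^*\cO_y)$, and $R'\otimes\pi^*\cO_y\in\U\cap D_y$
by Proposition~\ref{recover}. The lemma gives $\Hom(R',i_{y*}q_*K)=\Hom(i_y^*R',q_*K)=0$. Hence
$q_*K\in\V_y$. Thus $(\U_y,\V_y)$ is a t-structure.

Next we compare different fibres. Proposition~\ref{recover} and the adjunction between $i_{y*}$ and
$i_y^!\cong i_y^*[-\dim B]$ give
\begin{equation}\label{fib}
i_y^*\,\U\subset\U_y,\qquad i_y^!\,\V\subset\V_y .
\end{equation}
Let $G$ generate $D(X)$ in $d=2n$ steps, and let $R_k$, $K_k$ be as in \eqref{gen}. Consider the set
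\[\Omega=\{(v,w)\in B\times B\mid \Hom^{\le0}(i_v^*R_k,\,i_w^!K_l)=0\ \text{ for all }k,l\}.\]
By Lemma~\ref{open} and \eqref{fib}, it is a countable intersection of open sets containing the
diagonal. For $(v,w)\in\Omega$ we have $\Hom(i_v^*\U_G,i_w^!\V_G)=0$, and Theorem~\ref{det} yields
\[\Hom(i_v^*\,\U[2d],\ i_w^!\,\V)=0.\]
Since $i_{v*}M=\cO_v\boxtimes M$, every $M\in D(F)$ is a direct summand of $i_v^*i_{v*}M$, and likewise
of $i_w^!i_{w*}M$. Therefore $\Hom(\U_v[2d],\V_w)=0$, that is, $\U_v[2d]\subset\U_w$.

For arbitrary $v,z\in B$, a very general point $w$ satisfies $(v,w)\in\Omega$ and $(w,z)\in\Omega$.
Consequently
\[\U_v[4d]\subset\U_z\qquad\text{for all }v,z\in B.\]
Finally, $\U^\pi$ consists of those $E$ for which $i_z^*E\in\U_z$ for all $z$. So $\U^\pi$ is at distance
at most $4d$ from $(\U_y)^B$. By Proposition~\ref{recover} it is at distance at most $\dim B$ from $\U$.
It remains to note that $4d+\dim B\le9n$.
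\end{proof}

\begin{proof}[Proof of Lemma \ref{push}]
Let $r_1,r_2:B\times B\times F\to X$ and $r:B\times B\times F\to B\times B$ be the projections. The
complex
\[\mathcal N=r_*\RcHom(r_1^*R,\ r_2^!K)\]
is supported at the point $(y,y)$. Flat base change gives $r_{2*}r_1^*R=q^*q_*R$. For the diagonal
$\Delta\subset B\times B$ we have $r_{2*}(r_1^*R\otimes r^*\cO_\Delta)=R$. So, by adjunction,
\[\mathrm R\Gamma(\mathcal N)=\RHom(q_*R,q_*K),\qquad \RHom(\cO_\Delta,\mathcal N)=\RHom(R,K).\]
Suppose that $\mathcal N\ne0$, and let $\cH^b(\mathcal N)$ be its lowest nonzero cohomology sheaf. This
sheaf contains $\cO_{(y,y)}$, which is a quotient of $\cO_\Delta$. Hence $\Hom^b(R,K)\ne0$, and so
$b\ge1$. The first equality now proves the lemma.
\end{proof}

Take $F=\PP^1$. For each $k$, an object $E\in D(B\times\PP^1)$ lies in a canonical triangle
$E_1\boxtimes\cO(k+1)\to E\to E_0\boxtimes\cO(k)$ with $E_0,E_1\in D(B)$. For integers $u<v$ put
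\[\U(k,u,v)=\{E\mid E_0\in D^{\le u},\ E_1\in D^{\le v}\}.\]
This is the first half of a t-structure, glued as in \cite[\S2]{CP}. When $B$ is a point, these are the
bounded exceptional t-structures of \cite{GKR}.

\begin{Cor}
Let $B$ have finite Albanese map, and put $n=\dim B+1$. Every bounded t-structure on $D(B\times\PP^1)$
is at distance at most $9n+1$ from a shift of the standard one or from some $\U(k,u,v)$.
\end{Cor}
\begin{proof}
The t-structure $(\U_y,\V_y)$ on $\PP^1$ is bounded. By the classification in \cite[\S6]{GKR}, either
it has amplitude at most $1$, or it is exceptional with some parameters $k,u,v$. In the first case
$D^{\le m-1}\subset(\U_y)^B\subset D^{\le m}$ for some $m$. In the second, $(\U_y)^B=\U(k,u,v)$, because
the formation of $E_0$ and $E_1$ commutes with restriction to the fibres. Apply Theorem~\ref{product}.
\end{proof}

\section{Varieties of irregularity zero}\label{REG}

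\noindent It remains to see what happens when the Albanese map is constant. Suppose that
$H^1(X,\cO_X)=0$. For $m\ge1$ put
\[\V_m=\{F\in D^{\ge1}\mid H^j(X,F)=0\ \text{ for } j\le m\},\]
and let $\U_m$ be the left orthogonal of $\V_m$.

\begin{Prop}\label{wide}
The pair $(\U_m,\V_m)$ is a bounded t-structure of amplitude $m$.
\end{Prop}
\begin{proof}
We have $\V_m[-1]\subset\V_m$ and $D^{\ge m+1}\subset\V_m\subset D^{\ge1}$. Therefore $\U_m[1]\subset\U_m$
and $D^{\le0}\subset\U_m\subset D^{\le m}$. Also $\cO_X[-m]\in\U_m$ and $\U_m\subset\U_{m+1}$.

We construct the truncation triangles by induction on $m$. For $m=1$ the pair is a tilt of a shift of the
standard t-structure, given by the torsion pair whose torsion free class consists of the sheaves without
sections. Suppose that $E\to F$ is a map with $F\in\V_m$ whose fibre lies in $\U_m$. Put
$W=H^{m+1}(X,F)$ and consider the evaluation triangle
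\[W\otimes\cO_X[-m-1]\To F\To F'.\]
Then $F'\in D^{\ge1}$. The first map is an isomorphism on $H^{m+1}$, and $H^1(\cO_X)=0$. So
$H^j(X,F')=0$ for $j\le m+1$, that is, $F'\in\V_{m+1}$. By the octahedron axiom the fibre of $E\to F'$
lies in $\U_{m+1}$. This completes the induction.

In this construction $\cH^1(F)$ embeds in $\cH^1(F')$. Starting from $L^{-1}[-1]\in\V_1$, where $L$ is
an ample line bundle, we obtain an object of $\V_m$ with $\cH^1\ne0$. Hence $D^{\le1}\not\subset\U_m$.
Since $\cO_X[-m]\in\U_m$, the amplitude is exactly $m$.
\end{proof}

Let $I_x$ be the ideal sheaf of a point. We have $H^0(I_x)=H^1(I_x)=0$, so $I_x[-1]\in\V_2$. Thus
\[\cO_X[-2]\To\cO_x[-2]\To I_x[-1]\]
is a truncation triangle for $(\U_2,\V_2)$, and this t-structure restricts to no nonempty proper closed
subset of $X$. Combining this with Theorem~\ref{main}, we obtain the distinction between genus zero and
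positive genus in every dimension.

\begin{Thm}
A smooth projective variety $X$ of positive dimension has a nonempty proper closed subset to which all
t-structures on $D(X)$ restrict if and only if $H^1(X,\cO_X)\ne0$. In that case every Albanese fibre is
such a subset. Otherwise $D(X)$ has bounded t-structures of every amplitude.
\end{Thm}

\begin{thebibliography}{GKR}
\bibitem[AB]{AB} D.~Arinkin, R.~Bezrukavnikov. \emph{Perverse coherent sheaves}. Mosc. Math. J.
\textbf{10} (2010), 3--29.
\bibitem[AP]{AP} D.~Abramovich, A.~Polishchuk. \emph{Sheaves of t-structures and valuative criteria for
stable complexes}. J. reine angew. Math. \textbf{590} (2006), 89--130.
\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne. \emph{Faisceaux pervers}. Ast\'erisque
\textbf{100} (1982).
\bibitem[BV]{BV} A.~Bondal, M.~Van den Bergh. \emph{Generators and representability of functors in
commutative and noncommutative geometry}. Mosc. Math. J. \textbf{3} (2003), 1--36.
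\bibitem[CP]{CP} J.~Collins, A.~Polishchuk. \emph{Gluing stability conditions}. Adv. Theor. Math. Phys.
\textbf{14} (2010), 563--607.
\bibitem[FLZ]{FLZ} L.~Fu, C.~Li, X.~Zhao. \emph{Stability manifolds of varieties with finite Albanese
morphisms}. Trans. Amer. Math. Soc. \textbf{375} (2022), 5669--5690.
\bibitem[GKR]{GKR} A.~Gorodentsev, S.~Kuleshov, A.~Rudakov. \emph{Stability data and t-structures on a
triangulated category}. arXiv preprint, December 2003.
\bibitem[HRS]{HRS} D.~Happel, I.~Reiten, S.~Smal\o. \emph{Tilting in abelian categories and quasitilted
algebras}. Mem. Amer. Math. Soc. \textbf{120} (1996), no.~575.
\bibitem[KO]{KO} K.~Kawatani, S.~Okawa. \emph{Nonexistence of semiorthogonal decompositions and sections
of the canonical bundle}. arXiv:1508.00564.
\bibitem[Mu]{Mu} S.~Mukai. \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard
sheaves}. Nagoya Math. J. \textbf{81} (1981), 153--175.
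\bibitem[Ne]{Ne} A.~Neeman. \emph{Bounded t-structures on the category of perfect complexes}.
arXiv:2202.08861.
\bibitem[Pi]{Pi} D.~Pirozhkov. \emph{Stably semiorthogonally indecomposable varieties}. \'Epijournal
G\'eom. Alg\'ebrique \textbf{7} (2023).
\bibitem[Po1]{Po1} A.~Polishchuk. \emph{Constant families of t-structures on derived categories of
coherent sheaves}. Mosc. Math. J. \textbf{7} (2007), 109--134.
\bibitem[Po2]{Po2} A.~Polishchuk. \emph{Boundary t-structures on derived categories of abelian
surfaces.~I}. arXiv:2612.02775.
\bibitem[Ro]{Ro} R.~Rouquier. \emph{Dimensions of triangulated categories}. J. K-Theory \textbf{1}
(2008), 193--256.
\end{thebibliography}

\end{document}
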